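\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\Rips}{\mathcal R}
\newcommand{\PIP}{\mathrm{PIP}}
\newcommand{\conv}{\mathrm{conv}}

\title{On finiteness properties of piecewise integral projective groups of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
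\maketitle

\begin{abstract}
We prove that the group of piecewise integral projective homeomorphisms of any compact surface is of type $F_\infty$. These groups are the two-dimensional versions of Thompson's groups $F$ and $T$. In particular, the group of piecewise $\mathrm{GL}_3(\Z)$ homeomorphisms of $\R^3$, which is the automorphism group of the free abelian lattice-ordered group of rank 3, is finitely presented. The main step is a boundedness theorem for the higher relations between smooth toric threefolds.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{History of piecewise integral projective groups}

Thompson introduced his groups $F$ and $T$ in 1965. Thurston later observed that they are the groups of orientation-preserving homeomorphisms of the interval and the circle which are piecewise in $\mathrm{PSL}_2(\Z)$, with rational break points. Recall that a group is \emph{of type $F_n$} if it has a classifying space with finite $n$-skeleton, and \emph{of type $F_\infty$} if this holds for every $n$. Type $F_2$ means finitely presented.

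\begin{theorem*}[\cite{BG84}, \cite{Bro87}]
The groups $F$ and $T$ are of type $F_\infty$.
\end{theorem*}

Thurston's description makes sense in every dimension. The group $\PIP(\Delta_n)$ of piecewise integral projective homeomorphisms of the $n$-simplex is defined in \cite[Section 7]{CFP96}, and the same definition gives a group $\PIP(M)$ for every triangulated manifold $M$. For the sphere $S^{n-1}$ one obtains the homeomorphisms of $\R^n$ which are given by matrices in $\mathrm{GL}_n(\Z)$ on the cones of a rational fan. This is the tropical analogue of the Cremona group of rank $n$. By \cite{Bey77}, it is also the automorphism group of the free abelian lattice-ordered group of rank $n$.

The basic finiteness problem is whether the above theorem survives beyond dimension one. For Brin's groups $nV$, the answer is positive \cite{FMWZ13}. These groups act on Cantor sets, so the pieces of a subdivision can be modified independently. For homeomorphisms of a manifold the pieces have to fit together. To our knowledge, it was not known whether $\PIP(M)$ is finitely presented for any compact manifold of dimension at least 2.

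\subsection{Relations between toric blow-ups}

The group $\PIP(M)$ permutes the smooth fans on the cone over $M$, so the problem belongs to toric birational geometry. For a surface $M$, the relevant varieties are threefolds.

\begin{theorem*}[\cite{Dan83}; \cite{Mor96}, \cite{Wlo97} in all dimensions]
Two smooth three-dimensional fans with the same support are connected by smooth blow-ups and blow-downs.
\end{theorem*}

Tschinkel and Zhang \cite{TZ26} recently proved that the blow-ups can be performed first. These results provide factorizations, but they do not bound the relations between factorizations.

Relations are accessible through the geography of log models \cite{SC11}, \cite{HM13}. Kaloghiros \cite{Kal13} used it to describe the relations between Sarkisov links. He \cite{He23} assembled the faces of all geographies into a contractible complex which contains the relations of every order. We use this technique in a toric and birational setting, where the statement we need has a short direct proof. However, the resulting models are singular, and their cells have infinitely many local types in each dimension. Our main task is to replace them by smooth models with finitely many local types.

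\subsection{Main results}

\begin{theorem}[Finiteness]\label{thm:main}
Let $M$ be a compact connected surface, possibly non-orientable and possibly with boundary. Then $\PIP(M)$ is of type $F_\infty$.
\end{theorem}

\begin{corollary}
The following groups are finitely presented and have finitely generated integral homology in every degree:
\begin{enumerate}[label=(\arabic*)]
\item the group of piecewise $\mathrm{GL}_3(\Z)$ homeomorphisms of $\R^3$, that is, the automorphism group of the free abelian lattice-ordered group of rank 3;
\item the group $\PIP(\Delta_2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take for $M$ the boundary of the octahedron in (1), and a triangle in (2).
\end{proof}

Theorem \ref{thm:main} rests on the following statement about smooth fans. Let $\Rips_D$ be the simplicial complex of finite sets of smooth fans, any two of which differ by a modification of size at most $D$ (cf. Definition \ref{def:close}).

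\begin{theorem}[Boundedness of syzygies]\label{thm:syz}
Let $G=\PIP(M)$, and let $EG$ be a contractible free $G$-CW complex. For every $k$ there are an integer $D$ and a $G$-equivariant map from the $(k+1)$-skeleton of $EG$ to $\Rips_D$.
\end{theorem}

\subsection{Outline of the article and sketch of the proof}

In Section \ref{sec:prelim}, we fix the definitions and recall two theorems on lattice polytopes.

In Section \ref{sec:unif}, we give criteria for families of sets of smooth fans to be highly connected with uniform constants.

In Section \ref{sec:geo}, we construct the geography. It gives highly connected posets of singular models. Each cone of such a model is spanned by a lattice polytope with few lattice points.

In Section \ref{sec:res}, we attach to each model a set of resolutions, and prove that these sets are uniformly connected. The point is that a polytope with few lattice points and large volume has width one. The resolutions of its cone are then described by planar lattice triangulations and by integer parameters which can be increased freely.

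In Section \ref{sec:red}, we show that a fan with many cones can be simplified in many independent places. This allows us to deform families of fans into a cocompact complex.

In Section \ref{sec:proof}, we prove the main theorems. The topological results that we quote are stated in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\begin{convention}
We fix a simplicial triangulation of $M$ and an integer $k\geq 1$. A quantity is \emph{bounded} if it has a bound that depends only on $M$, on $k$, and on constants already chosen.
\end{convention}

\subsection{Fans and triangulations}

Consider the real vector space with basis the vertices of $M$. Each triangle of $M$ spans a coordinate cone $\R^3_{\geq0}$, with lattice $\Z^3$. Let $\widehat M$ be the union of these cones. A continuous map is \emph{piecewise unimodular} if its source is a finite union of three-dimensional rational cones, on each of which it is given by an isomorphism of lattices. We let $G=\PIP(M)$ be the group of piecewise unimodular homeomorphisms of $\widehat M$.

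\begin{definition}[Fans]
A \emph{cone} in $M$ is a pointed rational three-dimensional cone $C\subset\R^3$ with a piecewise unimodular embedding $C\to\widehat M$, up to the action of $\mathrm{GL}_3(\Z)$. Thus a cone carries a linear structure, which is not determined by its image. It is a \emph{triangle} if $C$ is spanned by a basis of $\Z^3$.

Two cones are \emph{compatible} if they meet in a common face and induce the same linear structure on it. A \emph{fan} is a finite set of pairwise compatible cones which covers $\widehat M$. A \emph{triangulation} is a fan consisting of triangles. We denote the set of triangulations by $\T$.
\end{definition}

We identify rays with their primitive generators, and call two-dimensional faces \emph{edges}. In a \emph{subdivision} of a fan, the inclusions of cones are required to be linear. The \emph{blow-up} of an edge or a triangle is the star subdivision at the sum of its generators.

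An isomorphism between the abstract simplicial complexes of two triangulations extends linearly to an element of $G$. Hence $G$ acts on $\T$ with finite stabilizers, and for every $N$ there are finitely many orbits of triangulations with at most $N$ triangles.

\begin{definition}[Projective subdivisions]
Let $W\in\T$ subdivide $\Sigma\in\T$. Let $\Phi(W/\Sigma)$ be the set of continuous functions on $\widehat M$ which, on each triangle of $\Sigma$, are convex and have the triangles of $W$ as their maximal domains of linearity. It is an open convex cone in $\R^V$, where $V$ is the set of rays of $W$. We write $\Sigma\preceq W$ if it is not empty. This is a partial order on $\T$.
\end{definition}

\begin{lemma}\label{lem:directed}
The poset $\T$ is directed. In particular, its order complex $|\T|$ is contractible.
\end{lemma}

\begin{proof}
Let $\Sigma_1,\Sigma_2\in\T$, and let $\Sigma'$ be a common subdivision. Realize $\Sigma_i$ as a fan of coordinate cones. Choose rational linear forms $\ell$ whose kernels cut out the faces of $\Sigma'$. The function $\sum|\ell|$ defines a projective subdivision $W_i$ of $\Sigma_i$ which subdivides $\Sigma'$. The function defining $W_2$ is convex on the cones of $W_1$, and conversely. So the coarsest common subdivision of $W_1$ and $W_2$ is projective over both. We resolve it by star subdivisions, which are projective.
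\end{proof}

\subsection{Modifications of bounded size}

\begin{definition}\label{def:close}
Let $A$ be a finite set of triangles. Its \emph{size} $\|A\|$ is the least number of pairwise compatible triangles which have the same union as $A$ and subdivide every member of $A$. The size does not increase when we pass to a subset.

Two triangulations are \emph{$D$-close} if their symmetric difference has size at most $D$. For $F\subseteq\T$, let $\Rips_D(F)$ be the simplicial complex of finite sets of pairwise $D$-close members of $F$. We put $\Rips_D=\Rips_D(\T)$.
\end{definition}

\begin{lemma}\label{lem:close}
Fix $D$ and $n$.
\begin{enumerate}[label=(\arabic*)]
\item A triangle has finitely many subdivisions into at most $D$ triangles.
\item A triangulation is $D$-close to finitely many others.
\item If consecutive members of $\Sigma_0,\dots,\Sigma_n$ are $D$-close, then $\bigcup\Sigma_i\setminus\bigcap\Sigma_i$ has bounded size.
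\item Suppose that $\Sigma,\Sigma'$ are $D$-close and subdivide the same fan. If $\tau\in\Sigma$ and $\tau'\in\Sigma'$ have a common interior point, then the generators of $\tau'$ have bounded coordinates in the basis of $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be the sum of the coordinates on $\R^3_{\geq0}$. A triangle spanned by $v_1,v_2,v_3$ occupies the fraction $1/(h(v_1)h(v_2)h(v_3))$ of the area of the section $h=1$. The number 1 is a sum of at most $D$ unit fractions in finitely many ways. So $h$ is bounded on the rays of the subdivision. This is (1).

A $D$-close triangulation is obtained by subdividing at most $D$ triangles and regrouping the pieces. By (1), both steps allow finitely many choices, including the linear structures of the new triangles. This is (2).

In (3), all changes take place in a subcomplex of $\Sigma_0$ with at most $nD$ triangles. There are finitely many such complexes up to isomorphism. By the argument for (2), each carries finitely many sequences as in (3), and the claim follows.

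In (4), either $\tau=\tau'$, or both contain a triangle of the common subdivision. So (4) follows from (1).
\end{proof}

\subsection{Lattice polytopes}

A lattice polytope has \emph{width one} if it lies between two consecutive lattice planes. We normalize volumes so that a unimodular simplex has volume 1. There are finitely many lattice 3-polytopes of bounded volume, up to affine unimodular equivalence \cite{LZ91}.

\begin{theorem}\label{thm:width}
\begin{enumerate}[label=(\arabic*)]
\item \emph{\cite{Whi64}} A lattice 3-polytope with exactly four lattice points has width one.
\item \emph{\cite{BS16}} For every $n$, there are finitely many lattice 3-polytopes with $n$ lattice points and width greater than one, up to equivalence.
\end{enumerate}
\end{theorem}

For a finite set $S\subset\Z^3\setminus\{0\}$ which spans $\R^3$, put
$$
P_S=\conv(S\cup\{0\}),\qquad \Lambda(S)=\{m\in\mathrm{Hom}(\Z^3,\Z)\setminus\{0\}\mid m(S)\subseteq\{0,1\}\}.
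$$
Thus $P_S$ has width one if and only if $\Lambda(S)\neq\emptyset$.

\begin{lemma}\label{lem:large}
There is a constant $B$ with the following property. If $P_S$ has at most $k+5$ lattice points and volume greater than $B$, then one of the following holds.
\begin{enumerate}[label=(\Roman*)]
\item $\Lambda(S)$ has one element $m$.
\item $\Lambda(S)$ has two elements $m,m'$. The map $(m,m'):\Z^3\to\Z^2$ is surjective, with kernel $\Z e$. There are points $a,b,c\in S$ over $(1,0),(0,1),(1,1)$, and any such points satisfy $c=a+b+qe$ with $|q|\geq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $B$, Theorem \ref{thm:width} gives $\Lambda(S)\neq\emptyset$. Let $m\neq m'$ be in $\Lambda(S)$. They are linearly independent, so the image of $S$ in $\{0,1\}^2$ contains a basis of $\Z^2$. The lattice points of $P_S$ lie on at most four segments parallel to $e$, each of length at most $k+4$. If there are only three segments, or if $|q|\leq2$ for some $a,b,c$, then the volume is bounded. We exclude this by increasing $B$.

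Now let $m''\in\Lambda(S)$. Then $q\,m''(e)=m''(c)-m''(a)-m''(b)$ lies in $[-2,1]$, so $m''(e)=0$. Hence $(m''(a),m''(b))$ is $(1,0)$ or $(0,1)$, and $m''$ is $m$ or $m'$.
\end{proof}

\section{Uniformly connected families}\label{sec:unif}

\subsection{Basic definitions}

\begin{definition}
A family of nonempty subsets of $\T$ is \emph{uniformly connected} if for every $D$ there is $D'\geq D$ such that, for every $F$ in the family and every $0\leq i\leq k$, each map $S^i\to\Rips_D(F)$ is null-homotopic in $\Rips_{D'}(F)$.
\end{definition}

In this section, all constants are independent of the member of the family.

A \emph{carrier} on a CW complex assigns a set $F(e)\subseteq\T$ to each cell $e$, so that $F(e')\subseteq F(e)$ whenever $e'$ lies in the smallest subcomplex containing $e$. A map to $\Rips_D$ is \emph{carried} if it sends each cell $e$ into $\Rips_D(F(e))$.

\begin{lemma}[Carriers]\label{lem:carrier}
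Consider a carrier on $X$ with values in a uniformly connected family.
\begin{enumerate}[label=(\arabic*)]
\item If $\dim X\leq k+1$, there is a carried map $X\to\Rips_D$, where $D$ depends only on the family. If $X$ is a free $G$-complex and the carrier is equivariant, the map can be chosen equivariant.
\item If $\dim X\leq k$, two carried maps $X\to\Rips_D$ are joined by a carried homotopy in $\Rips_{D'}$, where $D'$ depends only on $D$ and the family.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend the map, or the homotopy, over one skeleton at a time. The constant increases at most $k+1$ times. In the equivariant case, extend over one cell in each orbit.
\end{proof}

We say that $F^\circ\subseteq F$ is \emph{dense} if there is a constant $D_0$ such that every member of $F$ is $D_0$-close to a member of $F^\circ$.

\begin{lemma}[Dense subsets]\label{lem:dense}
If the sets $F$ have dense subsets $F^\circ$ which are uniformly connected, then the sets $F$ are uniformly connected.
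\end{lemma}

\begin{proof}
Send each member of $F$ to a $D_0$-close member of $F^\circ$. By Lemma \ref{lem:close}(3), for bounded $D'$ this defines a simplicial map $\Rips_D(F)\to\Rips_{D'}(F^\circ)$ which is contiguous to the inclusion in $\Rips_{D'}(F)$.
\end{proof}

\subsection{Two criteria}

The first criterion removes parameters which can be increased freely.

\begin{proposition}\label{prop:fibration}
Suppose that each set $F$ of a family has a map $\pi:F\to\Z^I$, where $I$ is a finite set depending on $F$, such that:
\begin{enumerate}[label=(\arabic*)]
\item for every $D$, the distance $\|\pi(\Sigma)-\pi(\Sigma')\|_1$ is bounded on $D$-close pairs;
\item there is $D_0$ such that, for every $\Sigma\in F$ and every standard basis vector $\mathbf e_i$, some $\Sigma'\in F$ is $D_0$-close to $\Sigma$ and has $\pi(\Sigma')=\pi(\Sigma)+\mathbf e_i$;
\item the nonempty fibres of the maps $\pi$ are uniformly connected.
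\end{enumerate}
Then the sets $F$ are uniformly connected.
\end{proposition}

\begin{proof}
Put $Q=\pi(F)+\R^I_{\geq0}$. This is a union of unit cubes, and by (2) its vertex set is $\pi(F)$. A \emph{box} is a product of compact intervals with integer endpoints. If a box $J$ meets $Q$, then $J\cap Q$ is star-shaped about the top corner of $J$. In particular, $Q$ is contractible.

Consider boxes $J$ of bounded $\ell^1$-diameter which meet $Q$. By (2), the fibre over the top corner is dense in $\pi^{-1}(J)$. So these sets $\pi^{-1}(J)$ are uniformly connected. Lemma \ref{lem:carrier} gives a map $s:Q^{(k+1)}\to\Rips_{D_1}(F)$ carried by $J\mapsto\pi^{-1}(J)$, where $J$ runs through the unit cubes and $D_1$ is bounded.

Let $f:S^i\to\Rips_D(F)$ be simplicial, with $i\leq k$. For a simplex $\alpha$ of $S^i$, let $J_\alpha$ be the smallest box containing the images under $\pi f$ of its vertices. Its diameter is bounded by (1). As $J_\alpha\cap Q$ is contractible, there is a cellular map $g:S^i\to Q$ with $g(\alpha)\subseteq J_\alpha$. Both $f$ and $sg$ are carried by $\alpha\mapsto\pi^{-1}(J_\alpha)$. Hence they are homotopic in $\Rips_{D'}(F)$ for bounded $D'$. Finally, $g$ is null-homotopic in $Q^{(k+1)}$.
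\end{proof}

The second criterion concerns planar lattice triangulations. It is based on Lawson's flip algorithm \cite{Law77}; see \cite{CMSS15} for the lattice case.

\begin{construction}[Flip sets]
Let $\Sigma\in\T$ subdivide a fan. A \emph{patch} is a set of triangles of $\Sigma$ which lie in one cone of that fan, and whose generators satisfy $m=1$ for one integral linear form $m$. A patch is thus a unimodular triangulation of a region $\Omega$ in the lattice plane $m=1$. The region need not be convex or connected.

Given any number of disjoint patches, their \emph{flip set} consists of the triangulations obtained from $\Sigma$ by replacing each patch by an arbitrary unimodular triangulation of its region.
\end{construction}

\begin{proposition}\label{prop:flip}
The family of all flip sets is uniformly connected.
\end{proposition}

\begin{proof}
A \emph{flip} changes the diagonal of a parallelogram formed by two triangles in one region. Let $Z$ be the cube complex whose vertices are the members of a flip set $F$, and whose cubes are spanned by flips in disjoint pairs of triangles.

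First we show that $Z$ is contractible. On each plane choose a positive definite quadratic form $\mathsf q$ for which no two nonzero lattice vectors are orthogonal. The \emph{lift} of a triangulation is the piecewise affine function which agrees with $\mathsf q$ at its vertices. Consider adjacent triangles $abc$ and $abd$. We have $c+d=a+b+j(b-a)$ with $j\in\Z$.

If $j\neq0$, then $a$ or $b$ is a convex combination of the other three points, so the lift is strictly convex across $ab$. If $j=0$, then
$$
\mathsf q(c)+\mathsf q(d)-\mathsf q(a)-\mathsf q(b)=2\langle a-c,b-c\rangle\neq0 .
$$
Thus the lift is strictly convex across $ab$, unless $ab$ can be flipped and is opposite to an obtuse angle in both triangles. In that case the flip lowers the lift. A triangle has at most one obtuse angle, so the lowering flips involve disjoint pairs of triangles.

A lift which admits no lowering flip is convex on every triangle contained in the region. So it lies below every other lift. By strict convexity, only one member of $F$ has this property. The sum of the integrals of the lifts is therefore a Morse function on $Z$ with one local minimum, and all other descending links are simplices. By Lemma \ref{lem:morse}, $Z$ is contractible.

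The vertices of a $j$-cube are pairwise $4j$-close. So there is a map $s:Z^{(k+1)}\to\Rips_{4k+4}(F)$ sending each cube into the simplex on its vertices. Let $f:S^i\to\Rips_D(F)$ be simplicial, with $i\leq k$. For a simplex $\alpha$, let $Z_\alpha\subseteq Z$ be spanned by the triangulations which contain all triangles common to the members of $f(\alpha)$. This is the complex of a flip set with at most $(k+1)D$ triangles in its patches. It is therefore contractible and has a bounded number of vertices. By Lemma \ref{lem:close}(3), these span a simplex of $\Rips_{D'}(F)$ for bounded $D'$.

Choose a cellular map $g:S^i\to Z$ with $g(\alpha)\subseteq Z_\alpha$. Then $f$ is homotopic to $sg$ in $\Rips_{D'}(F)$, and $g$ is null-homotopic in $Z^{(k+1)}$.
\end{proof}

\section{Geography of toric models}\label{sec:geo}

The following construction is the toric form of the geography of the divisors $K_W+A$, with $A$ ample over the base. Its strata are cut out by a translate of the secondary fan of \cite{GKZ94}.

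\begin{construction}[Models]
Let $\Sigma\preceq W$, let $V$ be the set of rays of $W$, and let $\varphi\in\Phi(W/\Sigma)$. On each triangle $\sigma$ of $\Sigma$, let $\psi$ be the largest convex positively homogeneous function such that
$$
\psi(v)\leq\varphi(v)-1\qquad\text{for all }v\in V\cap\sigma .
$$
These functions agree on common faces, and their maximal domains of linearity form a fan. We call $v\in V$ \emph{marked} if equality holds. Every ray of the fan is marked. The fan together with its marked points is the \emph{model} $\mathfrak c(\varphi)$. For a cone $C$ of the model, $S_C$ denotes the set of marked points in $C$.
\begin{enumerate}[label=(\arabic*)]
\item \emph{Order.} We write $\mathfrak c'\leq\mathfrak c$ if $\mathfrak c'$ subdivides $\mathfrak c$ and every marked point of $\mathfrak c'$ is marked in $\mathfrak c$.
\item \emph{Rank.} Consider the vector space with basis the marked points. The \emph{rank} of $\mathfrak c$ is the dimension of the subspace spanned by the linear relations within the sets $S_C$. It is monotone for the order.
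\item \emph{Posets.} Let $K(W/\Sigma)$ be the finite poset of the models $\mathfrak c(\varphi)$ of rank at most $k+1$. Let $K$ be the union of these posets over all pairs $\Sigma\preceq W$. The group $G$ acts on $K$.
\end{enumerate}
\end{construction}

\begin{lemma}\label{lem:model}
Let $\mathfrak c\in K$, and let $C$ be one of its cones.
\begin{enumerate}[label=(\arabic*)]
\item The lattice points of $P_{S_C}$ are $0$ and the points of $S_C$. Moreover $|S_C|\leq k+4$.
\item Consecutive marked points on an edge of $C$ form a basis of the lattice of that edge.
\item The number of cones of $\mathfrak c$ with $|S_C|>3$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $\psi|_C$ to a linear function $\lambda$ on the triangle $\sigma\supseteq C$ of $\Sigma$. Then $\lambda\leq\psi$. So $\theta=\varphi-\lambda$ is convex on $\sigma$, linear on the triangles of $W$, and at least 1 on $V\cap\sigma$. As $W$ is smooth, we get
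\begin{equation}\label{eq:two}
\theta\geq2\quad\text{at every nonzero lattice point of $\sigma$ which is not in }V.
\end{equation}
By convexity, $\theta\leq1$ on $P_{S_C}$. Hence every nonzero lattice point of $P_{S_C}$ is marked. Also $|S_C|-3$ is at most the rank. This is (1), and (2) follows from it.

The space of relations has a basis of at most $k+1$ minimal relations, each involving at most four points. So at most $4k+4$ marked points occur in relations. A cone with $|S_C|>3$ contains a minimal dependent set of such points, and this set lies in at most two cones. This is (3).
\end{proof}

\begin{proposition}\label{prop:geo}
\begin{enumerate}[label=(\arabic*)]
\item The order complex of $K(W/\Sigma)$ is $k$-connected.
\item If $\Sigma\preceq\Sigma'\preceq W'\preceq W$, then $K(W'/\Sigma')\subseteq K(W/\Sigma)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U\subseteq\Phi(W/\Sigma)$ be the locus where the rank is at most $k+1$. For $\varphi'$ near $\varphi$ we have $\mathfrak c(\varphi')\leq\mathfrak c(\varphi)$, so $U$ is open. The functions with a given model of rank $j$ lie in an affine subspace of codimension $j$. Since $\Phi(W/\Sigma)$ is open and convex, $U$ is $k$-connected by general position.

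Suppose that $\mathfrak c(\varphi_1)\leq\mathfrak c(\varphi_0)$. For $0<t\leq1$, the function attached to $(1-t)\varphi_0+t\varphi_1$ is $(1-t)\psi_0+t\psi_1$, and the model is $\mathfrak c(\varphi_1)$. So the open set $\{\varphi\mid\mathfrak c(\varphi)\leq\mathfrak c(\varphi_0)\}$ is star-shaped. Now (1) follows from Theorem \ref{thm:mccord}.

For (2), take $\varphi\in\Phi(W'/\Sigma')$. Adding a large multiple of an element of $\Phi(\Sigma'/\Sigma)$ moves $\varphi$ into $\Phi(W'/\Sigma)$ and does not change its model. Next choose $\eta\in\Phi(W/\Sigma)$. Let $\eta'$ be linear on the triangles of $W'$ and agree with $\eta$ on the rays of $W'$. For small $\varepsilon>0$, the function $\varphi+\varepsilon(\eta-\eta')$ belongs to $\Phi(W/\Sigma)$ and agrees with $\varphi$ on the rays of $W'$. By \eqref{eq:two}, $\psi$ satisfies the inequalities at the other rays of $W$ strictly. So the model is again unchanged.
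\end{proof}

\begin{example}
Let $a,b$ be coprime positive integers. The weighted blow-up with weights $(1,a,b)$ gives a model of rank 1 with
$$
S_C=\{(1,0,0),(0,1,0),(0,0,1),(1,a,b)\}.
$$
Thus the volume of $P_{S_C}$ is unbounded already in rank 1. For large volume we are in case (I) of Lemma \ref{lem:large} if $a,b\geq2$, and in case (II) otherwise.
\end{example}

\section{Resolutions of models}\label{sec:res}

\subsection{Admissible resolutions}

\begin{definition}
Let $C$ be a cone of a model $\mathfrak c\in K$, and put $S=S_C$. We call $C$ \emph{simple} if $|S|=3$. Otherwise we call it \emph{large} if $P_S$ has volume greater than $B$, and \emph{small} if not. For a large cone put
$$
H(S)=\{v\in C\cap\Z^3\mid m(v)\leq1\text{ for all }m\in\Lambda(S)\}.
$$
For a simple or small cone, let $H(S)$ be the union of the Hilbert bases of the cones spanned by independent triples in $S$.

An \emph{admissible resolution} of $\mathfrak c$ is a triangulation subdividing $\mathfrak c$ such that, for each cone $C$, its rays in $C$ belong to $H(S_C)$ and its rays on $\partial C$ belong to $S_C$. We denote the set of admissible resolutions by $F(\mathfrak c)$.
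\end{definition}

For a simple cone these are Danilov's economic resolutions \cite{Dan83}. We recall their description.

\begin{lemma}\label{lem:simple}
A simple cone $C$ has smooth subdivisions with rays in $H(S_C)$. They do not subdivide $\partial C$. They consist of some fixed triangles and an arbitrary unimodular triangulation of a fixed, possibly empty, planar region.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:model} and Theorem \ref{thm:width}, there is $m\in\Lambda(S_C)$. If $m$ vanishes on none or on two of the generators, then $C$ is smooth. Otherwise $S_C=\{r,v,v'\}$, where $m(r)=0$ and $m(v)=m(v')=1$.

The section of $C$ by the plane $m=1$ is the half-strip $[v,v']+\R_{\geq0}r$. Let $v=p_0,p_1,\dots,p_w=v'$ be its first lattice points on the successive lattice lines parallel to $r$. The Hilbert basis is $\{r,p_0,\dots,p_w\}$. A smooth subdivision with these rays consists of the triangles $(r,p_{j-1},p_j)$ and of any unimodular triangulation of the polygon $p_0p_1\cdots p_w$.
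\end{proof}

\begin{lemma}\label{lem:monotone}
The sets $F(\mathfrak c)$ are nonempty and depend $G$-equivariantly on $\mathfrak c$. If $\mathfrak c'\leq\mathfrak c$, then $F(\mathfrak c')\subseteq F(\mathfrak c)$.
\end{lemma}

\begin{proof}
Equivariance is clear. Suppose that $m$ takes values in $\{0,1\}$ on the generators of a cone. A lattice point of the cone with $m=j\geq2$ lies in $j$ times a lattice polygon in the section $m=1$. Hence it is a sum of $j$ lattice points of this section. So $m\leq1$ on the Hilbert basis.

Now let $C'\subseteq C$ be cones of $\mathfrak c'$ and $\mathfrak c$. Then $S_{C'}\subseteq S_C$ and $\Lambda(S_C)\subseteq\Lambda(S_{C'})$, and if $C'$ is large, so is $C$. In all cases we get $H(S_{C'})\subseteq H(S_C)$. A ray on $\partial C$ lies on the boundary of a cone of $\mathfrak c'$. This proves the inclusion.

Finally, subdivide each cone $C$ simplicially, with $S_C$ as the set of rays. By Lemma \ref{lem:model}(1), the generators of each piece span with $0$ a tetrahedron with four lattice points. Resolving the pieces as in Lemma \ref{lem:simple} gives a member of $F(\mathfrak c)$ in which every marked point is a ray.
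\end{proof}

\subsection{Connectivity of the set of resolutions}

\begin{theorem}\label{thm:res}
The family $\{F(\mathfrak c)\mid\mathfrak c\in K\}$ is uniformly connected.
\end{theorem}

\begin{proof}
We first pass to a dense subset $F^\circ\subseteq F(\mathfrak c)$, by making a bounded number of modifications of bounded size. Then we apply Proposition \ref{prop:fibration} twice. Recall that the number of small and large cones is bounded.

\medskip\noindent\textbf{Step 1: Edges and small cones.}
By Lemma \ref{lem:model}(2), the marked points on an edge of $\mathfrak c$ define a smooth subdivision of that edge. It refines the subdivision induced by any admissible resolution. Every smooth subdivision of a smooth two-dimensional cone is an iterated blow-up. So a bounded number of blow-ups of edges, all within $F(\mathfrak c)$, makes every marked point on every edge a ray. We require this of the members of $F^\circ$. The subdivision of each $\partial C$ is now fixed.

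There are finitely many small marked cones up to isomorphism, and for each of them $H(S)$ is finite. So we may also prescribe the subdivision of every small cone.

\medskip\noindent\textbf{Step 2: Large cones of type (I).}
Let $\Lambda(S_C)=\{m\}$. Every ray of an admissible resolution in $C$ has $m=0$ or $m=1$. The rays with $m=0$ lie on a proper face of $C$, so they are fixed. Call them $r_1,\dots,r_p$, in their order along this face. If there are none, the whole subdivision of $C$ is a patch and we impose no condition. Assume $p\geq1$.

For $1\leq i<p$, the edge $(r_i,r_{i+1})$ belongs to a unique triangle $(r_i,r_{i+1},z_i)$ in $C$, and $m(z_i)=1$. We call $z_i$ a \emph{corner}. Let $z_0$ and $z_p$ be the rays which precede $r_1$ and follow $r_p$ along $\partial C$. They are fixed and have $m=1$.

Every other triangle at $r_i$ in $C$ has the form $(r_i,v,v')$ with $m(v)=m(v')=1$. By smoothness, $v$ and $v'$ lie on adjacent lattice lines parallel to $r_i$ in the plane $m=1$. Hence $r_i$ has exactly one neighbour on each such line, from the line through $z_{i-1}$ to the line through $z_i$. We call the neighbours on the lines strictly between these two the \emph{tips} of $r_i$.

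We require of the members of $F^\circ$ that $z_{i-1}\neq z_i$ for $1\leq i\leq p$. This is automatic if $p=1$. Otherwise it is achieved by blowing up the triangles $(r_i,r_{i+1},z_i)$, and the new rays have $m=1$. The following statements then hold.
\begin{enumerate}[label=(\alph*)]
\item The edges $(z_i,r_i)$ and $(z_i,r_{i+1})$ at a corner are interior to $C$. Their blow-ups replace $z_i$ by $z_i+r_i$ and $z_i+r_{i+1}$ respectively, and keep the other corners.
\item If $v$ is a tip of $r_i$, the blow-up of $(v,r_i)$ replaces this tip by $v+r_i$. It keeps the corners and the other tips.
\item The corners and the tips determine all triangles which contain some $r_i$. The remaining triangles form a patch in the plane $m=1$.
\end{enumerate}
The blow-ups in (a) and (b), and arbitrary retriangulations of the patch in (c), preserve $F^\circ$.

\medskip\noindent\textbf{Step 3: Large cones of type (II).}
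Let $\Lambda(S_C)=\{m,m'\}$, and choose the sign of $e$ so that $-e\notin C$. A ray of an admissible resolution in $C$ is either $e$, or lies over $(1,0)$, $(0,1)$ or $(1,1)$. In the last three cases we say that it has type $a$, $b$ or $c$. The rays of types $a$ and $b$ lie on $\partial C$, and so does $e$ if $e\in C$. So they are marked, and their number is bounded.

The plane $\Pi=\{m=m'\}$ meets the interior of $C$. The only edges which cross it are those of type $(a,b)$. We blow up all such edges which are interior to $C$. Then we blow up any remaining triangle of type $(a,b,e)$. The new rays have type $c$. We may therefore require that the members of $F^\circ$ have no such interior edges and no such triangles.

A triangle crossing $\Pi$ now has an edge $(a,b)$ on $\partial C$. Suppose that its third ray $a'$ has type $a$. Then $a'=a\pm e$ and the edge $(a',b)$ also lies on $\partial C$. So $C\cap\Pi$ is spanned by $a+b$ and $a'+b$, which contradicts $|q|\geq3$ in Lemma \ref{lem:large}. Type $b$ is excluded in the same way. Hence the third ray has type $c$. By smoothness it is $a+b\pm e$, and the sign is determined by the side of the edge on which $C$ lies. Thus all triangles crossing $\Pi$ are fixed.

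The rest of $C\cap\Pi$ is a union of rays and edges. So the rays of type $c$ form a nonempty progression
$$
c_-,\ c_-+e,\ \dots,\ c_+ .
$$
The ray $c_-$ is fixed: it lies on $\partial C$, or it is the third ray of a crossing triangle. If $e\notin C$, the same holds for $c_+$.

If $e\in C$, there are exactly two triangles at $e$ in $C$. They are $(e,a_+,c_+)$ and $(e,b_+,c_+)$, where $a_+$ and $b_+$ are the neighbours of $e$ on $\partial C$. The blow-up of $(c_+,e)$ replaces $c_+$ by $c_++e$ and preserves $F^\circ$. In this case we call $c_+$ the \emph{tip} of $e$.

Once $c_+$ is given, the triangles which contain $e$ or cross $\Pi$ are determined. The others have rays of types $a,c$ or of types $b,c$. They form two patches, in the planes $m=1$ and $m'=1$, and retriangulating these preserves $F^\circ$.

\medskip\noindent\textbf{Step 4: Conclusion.}
Fix all corners and all tips in all large cones. By Steps 2 and 3 and Lemma \ref{lem:simple}, the corresponding subset of $F^\circ$ is empty or a flip set. These sets are uniformly connected by Proposition \ref{prop:flip}.

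Next fix only the corners. This fixes the lines which carry tips. Let $\pi$ record the position of each tip on its line, increasing in the direction of $r_i$ or $e$. Condition (2) of Proposition \ref{prop:fibration} was verified above. For condition (1), two $D$-close triangulations differ at a bounded number of tips. At each of these, the corresponding triangles overlap near $r_i$ or $e$. So the two positions differ by a bounded amount, by Lemma \ref{lem:close}(4). Hence the sets with fixed corners are uniformly connected.

Finally, let $\pi$ on $F^\circ$ record the coordinates of each corner $z_i$ in the basis $r_i,r_{i+1}$, measured from a fixed lattice point of the plane $m=1$. Condition (2) is (a). Condition (1) follows from Lemma \ref{lem:close}(4), since two triangles in $C$ on the edge $(r_i,r_{i+1})$ overlap. So the sets $F^\circ$ are uniformly connected, and Lemma \ref{lem:dense} finishes the proof.
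\end{proof}

\section{Reductions}\label{sec:red}

The complex $\Rips_D$ is not cocompact, because the number of triangles is unbounded. We remove large triangulations by Morse theory. The use of many independent simplifications follows the treatment of Thompson-like groups in \cite{Bro87} and \cite{BF19}.

\begin{lemma}[Independent reductions]\label{lem:red}
There is a constant $D_0$ with the following property. For every $n$, each triangulation $\Sigma$ with sufficiently many triangles has disjoint subsets $P_1,\dots,P_n$, and there are sets of triangles $P'_1,\dots,P'_n$, such that:
\begin{enumerate}[label=(\arabic*)]
\item $|P'_j|<|P_j|$ and $\|P_j\cup P'_j\|\leq D_0$;
\item every triangulation containing $P_j$ remains a triangulation when $P_j$ is replaced by $P'_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P\subsetneq\Sigma$ be connected in the dual graph. Glue its triangles along their common edges to obtain a simplicial surface $\widetilde P$. Let $Q\subseteq\partial\widetilde P$ consist of the $b(P)\geq1$ edges which are shared with triangles outside $P$. The map $\widetilde P\to M$ identifies only vertices of $Q$.

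The genus of $\widetilde P$ is bounded. Each boundary circle of $\widetilde P$ contains an edge of $Q$ or is a boundary circle of $M$. So there is a constant $\gamma$, depending only on $M$, such that $\widetilde P$ has a simplicial triangulation $P'$ which agrees with the given one on $Q$ and has at most $\gamma\,b(P)$ triangles. We apply two barycentric subdivisions relative to $Q$ and enlarge $\gamma$. Then $Q$ is a full subcomplex, and the closed star of any vertex outside $Q$ meets $Q$ in a single simplex or not at all.

By Theorem \ref{thm:alexander}, $P$ and $P'$ are related by stellar moves which keep $Q$. A stellar subdivision is realized by a blow-up, which identifies the two cone complexes piecewise unimodularly. In this way $P'$ becomes a set of triangles in $M$, with the same union as $P$ and the same linear structure on $Q$. The conditions on $Q$ ensure that these triangles are embedded and pairwise compatible. Each of them meets $Q$ in at most one simplex, which gives (2).

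Let $N=|\Sigma|$. By Theorem \ref{thm:sep}, we can delete at most $N/(4\gamma)$ edges from the dual graph so that every component has at most $t$ vertices, where $t$ is bounded. Assume $N>t$. The components satisfy $\sum b(P)\leq N/(2\gamma)$. So those with $|P|\leq\gamma\,b(P)$ contain at most $N/2$ triangles. Hence at least $N/(2t)$ components satisfy $|P'|<|P|$. There are finitely many pairs $(P,Q)$ with $|P|\leq t$ up to isomorphism. Fixing $P'$ for each of them gives $D_0$.
\end{proof}

We now enlarge the simplices of $\Rips_D$, so that any number of independent modifications can be made at once.

\begin{construction}[The complex $Y_D$]
Let $\alpha$ be a finite set of triangulations. Consider the graph on the triangles occurring in $\alpha$, in which incompatible triangles are joined. Its connected components are the \emph{clusters} of $\alpha$. Let $Y_D$ be the simplicial complex of the sets $\alpha$ all of whose clusters have size at most $D$. Let $Y_D^N$ be the full subcomplex on the triangulations with at most $N$ triangles.

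If $A$ is a cluster of $\{\Sigma,\Sigma'\}$, then $\Sigma\cap A$ and $\Sigma'\cap A$ have the same union. Hence
$$
\Sigma_A=(\Sigma\setminus A)\cup(\Sigma'\cap A)
$$
is a triangulation. By Lemma \ref{lem:close}(2) applied to these, $Y_D$ is locally finite. So $G$ acts on $Y_D^N$ with finite stabilizers and finitely many orbits of simplices.
\end{construction}

\begin{proposition}\label{prop:red}
For every $D\geq D_0$ there is $N$ such that the pair $(Y_D,Y_D^N)$ is $(k+1)$-connected.
\end{proposition}

\begin{proof}
Choose $N$ so that Lemma \ref{lem:red} applies with $n=(k+1)D+1$ whenever $|\Sigma|>N$. The set of all triangles is countable; choose an injection $\nu$ of it into $\mathbb N$. Order $\T$ lexicographically by the weight
$$
\Big(|\Sigma|,\ \sum_{\tau\in\Sigma}2^{\nu(\tau)}\Big).
$$
This is a well-order, and the vertices of $Y_D^N$ form an initial segment. We add the other vertices in this order. Adding $\Sigma$ cones off its descending link $L$, the part of its link spanned by smaller vertices. So it suffices to show that $L$ is $k$-connected.

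Let $\Sigma'$ be a vertex of $L$. The difference between the weights of $\Sigma'$ and $\Sigma$ is a sum over the clusters of $\{\Sigma,\Sigma'\}$. So $\Sigma_A<\Sigma$ for some cluster $A$. Choose one, and put $\delta(\Sigma')=\Sigma_A$. Since $\delta(\Sigma')$ only uses triangles of $\Sigma$ and $\Sigma'$, the map $\delta:L\to L$ is simplicial and contiguous to the identity. Moreover, $\delta(\Sigma')$ omits at most $D$ triangles of $\Sigma$.

Let $R_j$ be obtained from $\Sigma$ by replacing $P_j$ by $P'_j$. By Lemma \ref{lem:red}, the vertices $R_1,\dots,R_n$ span a simplex $\Delta$ of $L$. In particular, $L$ is not empty.

Let $f:S^i\to L$ be simplicial, with $i\leq k$. We replace $f$ by $\delta f$. For a simplex $\alpha$ of $S^i$, let $\Delta_\alpha$ be the face of $\Delta$ spanned by the $R_j$ such that $P_j$ is contained in every member of $f(\alpha)$. It is not empty, since $n>(k+1)D$. By Lemma \ref{lem:red}(2), the triangles of such a set $P'_j$ are compatible with all triangles outside $P_j$ which occur in $f(\alpha)$ or in $\Delta$. Hence $f(\alpha)\cup\Delta_\alpha$ is a simplex of $L$.

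Therefore $f$ extends to the subcomplex
$$
E=\Delta\cup\bigcup_\alpha\alpha*\Delta_\alpha
$$
of the join $S^i*\Delta$. It is obtained from $\Delta$ by attaching the simplices $\alpha*\Delta_\alpha$, in order of increasing $\dim\alpha$, along the contractible subcomplexes $\partial\alpha*\Delta_\alpha$. So $E$ is contractible and $f$ is null-homotopic.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:syz}]
By Lemma \ref{lem:directed}, $X=EG\times|\T|$ is a contractible free $G$-complex. It receives an equivariant cellular map from $EG$, so it suffices to define a map on $X^{(k+1)}$.

To a cell of $X$ over the chain $\Sigma_0\prec\dots\prec\Sigma_j$ we assign the subcomplex $|K(\Sigma_j/\Sigma_0)|$ of $|K|$. By Proposition \ref{prop:geo}, these subcomplexes are $k$-connected and increase with the chain. Extending over one orbit of cells at a time, we obtain an equivariant map $X^{(k+1)}\to|K|$. Equivariant cellular approximation of its graph gives
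$$
X^{(k+1)}\longrightarrow(X\times|K|)^{(k+1)}.
$$

To a cell of $X\times|K|$ over the chain $\mathfrak c_0<\dots<\mathfrak c_j$ we assign the set $F(\mathfrak c_j)$. This is an equivariant carrier by Lemma \ref{lem:monotone}, and its values are uniformly connected by Theorem \ref{thm:res}. Lemma \ref{lem:carrier} gives an equivariant map $(X\times|K|)^{(k+1)}\to\Rips_D$. The composition is the required map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the map of Theorem \ref{thm:syz}. We may assume that it is cellular, so its image lies in the $(k+1)$-skeleton of $\Rips_D$. By Lemma \ref{lem:close}(3), this skeleton is contained in $Y_{D'}$ for some $D'\geq D_0$.

Choose $N$ by Proposition \ref{prop:red}. As $G$ acts freely on $EG$, the map is equivariantly homotopic to a map $EG^{(k+1)}\to Y_{D'}^N$. By Corollary \ref{cor:brown}, $G$ is of type $F_{k+1}$. Since $k$ was arbitrary, $G$ is of type $F_\infty$.
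\end{proof}

\begin{remark}
The hypothesis $\dim M=2$ enters through Theorem \ref{thm:width}, Proposition \ref{prop:flip} and Lemma \ref{lem:red}. We do not know whether $\PIP(S^n)$ is finitely presented for $n\geq3$.
\end{remark}

\appendix
\section{Results from topology}

\begin{theorem}[\cite{McC66}]\label{thm:mccord}
Let $f:U\to P$ be a map from a topological space to a finite poset. If $f^{-1}(P_{\leq p})$ is open and contractible for every $p\in P$, then $U$ is weakly homotopy equivalent to the order complex of $P$.
\end{theorem}

\begin{lemma}[\cite{BB97}]\label{lem:morse}
Consider a function on a finite cube complex which is affine on cubes and nonconstant on edges. If one vertex has empty descending link and all others have contractible descending links, then the complex is contractible.
\end{lemma}

\begin{theorem}[\cite{Ale30}; relative form in \cite{TV92}]\label{thm:alexander}
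Two simplicial triangulations of a compact PL manifold which agree on a subpolyhedron $Q$ are related by stellar subdivisions and their inverses which do not change the triangulation of $Q$.
\end{theorem}

The next statement follows by applying the separator theorem of \cite{AST90} repeatedly, as in \cite{LT80}.

\begin{theorem}\label{thm:sep}
For every $\varepsilon>0$ there is $t$ with the following property. From any graph with $N$ vertices and degrees at most 3 which embeds in $M$, one can delete at most $\varepsilon N$ edges so that every component has at most $t$ vertices.
\end{theorem}

\begin{theorem}[Brown's criterion, \cite{Bro87}]
Suppose that every cocompact subcomplex $X_1\subseteq EG$ lies in a cocompact subcomplex $X_2$ in which all maps $S^i\to X_1$ with $i\leq k$ are null-homotopic. Then $G$ is of type $F_{k+1}$.
\end{theorem}

\begin{corollary}\label{cor:brown}
Let $G$ act on a simplicial complex $Y$ with finite stabilizers and finitely many orbits of simplices. If there is an equivariant map $EG^{(k+1)}\to Y$, then $G$ is of type $F_{k+1}$.
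\end{corollary}

\begin{proof}
Finite groups are of type $F_\infty$. So $Y\times EG$ is equivariantly homotopy equivalent to a free $G$-complex $Y'$ with finitely many orbits of cells in each dimension \cite[Section 6.1]{Geo08}. We obtain equivariant maps $EG^{(k+1)}\to Y'^{(k+1)}\to EG$. Their composition $\rho$ has image in a cocompact subcomplex $X_0$.

Let $X_1$ be cocompact. The restriction of $\rho$ to $X_1^{(k)}$ is equivariantly homotopic to the inclusion, and the homotopy lies in a cocompact subcomplex $X_2\supseteq X_0\cup X_1$. A sphere of dimension at most $k$ in $X_1^{(k)}$ bounds a disc in $EG^{(k+1)}$. Applying $\rho$ to this disc shows that the sphere is null-homotopic in $X_2$.
\end{proof}

\begin{thebibliography}{FMWZ13}
\bibitem[Ale30]{Ale30} J. W. Alexander, \emph{The combinatorial theory of complexes}, Ann. of Math. 31 (1930).
\bibitem[AST90]{AST90} N. Alon, P. Seymour, R. Thomas, \emph{A separator theorem for nonplanar graphs}, J. Amer. Math. Soc. 3 (1990).
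\bibitem[BF19]{BF19} J. Belk, B. Forrest, \emph{Rearrangement groups of fractals}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem[BB97]{BB97} M. Bestvina, N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).
\bibitem[Bey77]{Bey77} W. M. Beynon, \emph{Applications of duality in the theory of finitely generated lattice-ordered abelian groups}, Canad. J. Math. 29 (1977).
\bibitem[BS16]{BS16} M. Blanco, F. Santos, \emph{Lattice 3-polytopes with few lattice points}, SIAM J. Discrete Math. 30 (2016).
\bibitem[Bro87]{Bro87} K. S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987).
\bibitem[BG84]{BG84} K. S. Brown, R. Geoghegan, \emph{An infinite-dimensional torsion-free $FP_\infty$ group}, Invent. Math. 77 (1984).
\bibitem[CFP96]{CFP96} J. W. Cannon, W. J. Floyd, W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996).
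\bibitem[CMSS15]{CMSS15} P. Caputo, F. Martinelli, A. Sinclair, A. Stauffer, \emph{Random lattice triangulations: structure and algorithms}, Ann. Appl. Probab. 25 (2015).
\bibitem[Dan83]{Dan83} V. I. Danilov, \emph{The birational geometry of toric 3-folds}, Math. USSR-Izv. 21 (1983).
\bibitem[FMWZ13]{FMWZ13} M. Fluch, M. Marschler, S. Witzel, M. Zaremsky, \emph{The Brin--Thompson groups $sV$ are of type $F_\infty$}, Pacific J. Math. 266 (2013).
\bibitem[GKZ94]{GKZ94} I. M. Gelfand, M. M. Kapranov, A. V. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.
\bibitem[Geo08]{Geo08} R. Geoghegan, \emph{Topological methods in group theory}, Springer, 2008.
\bibitem[HM13]{HM13} C. Hacon, J. McKernan, \emph{The Sarkisov program}, J. Algebraic Geom. 22 (2013).
\bibitem[He23]{He23} Y. He, \emph{On syzygies of Mori fibre spaces}, arXiv preprint, 2023.
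\bibitem[Kal13]{Kal13} A.-S. Kaloghiros, \emph{Relations in the Sarkisov program}, Compos. Math. 149 (2013).
\bibitem[LZ91]{LZ91} J. C. Lagarias, G. M. Ziegler, \emph{Bounds for lattice polytopes containing a fixed number of interior points in a sublattice}, Canad. J. Math. 43 (1991).
\bibitem[Law77]{Law77} C. L. Lawson, \emph{Software for $C^1$ surface interpolation}, in Mathematical Software III, Academic Press, 1977.
\bibitem[LT80]{LT80} R. J. Lipton, R. E. Tarjan, \emph{Applications of a planar separator theorem}, SIAM J. Comput. 9 (1980).
\bibitem[McC66]{McC66} M. C. McCord, \emph{Singular homology groups and homotopy groups of finite topological spaces}, Duke Math. J. 33 (1966).
\bibitem[Mor96]{Mor96} R. Morelli, \emph{The birational geometry of toric varieties}, J. Algebraic Geom. 5 (1996).
\bibitem[SC11]{SC11} V. V. Shokurov, S. R. Choi, \emph{Geography of log models: theory and applications}, Cent. Eur. J. Math. 9 (2011).
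\bibitem[TZ26]{TZ26} Yu. Tschinkel, Zh. Zhang, \emph{Oda's conjecture in dimension 3}, arXiv:2612.15257.
\bibitem[TV92]{TV92} V. G. Turaev, O. Y. Viro, \emph{State sum invariants of 3-manifolds and quantum $6j$-symbols}, Topology 31 (1992).
\bibitem[Whi64]{Whi64} G. K. White, \emph{Lattice tetrahedra}, Canad. J. Math. 16 (1964).
\bibitem[W\l o97]{Wlo97} J. W\l odarczyk, \emph{Decomposition of birational toric maps in blow-ups and blow-downs}, Trans. Amer. Math. Soc. 349 (1997).
\end{thebibliography}

\end{document}
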